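\documentclass[11pt,letterpaper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\ind}[1]{\mathbb{I}[#1]}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CW}{\textsc{Counterweight}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\allowdisplaybreaks

\title{Balanced Allocations: The Heavily Loaded Case with Reinsertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study 2-choice allocation on $n$ bins when an oblivious adversary inserts, deletes and \emph{reinserts} balls, keeping at most $m$ of them present. A ball has the same two random bins every time it is inserted, and it cannot be moved while it is present. For $m=n$, a maximum load of $O(\log\log n)$ has been known since 1998. For $m\gg n$, every known upper bound exceeds $m/n$ by $\Omega(\sqrt{m/n})$. Bansal and Kuszmaul proved that a polynomial excess is unavoidable for strategies that ignore the identities of the balls, and this has been taken as evidence that tight balancing requires moving balls.

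We show that it does not. We give a 2-choice strategy that never moves a ball and that, for all $m\ge 2n$ and at any given moment of an arbitrarily long sequence, has maximum load
\[ m/n+\log_2\log n+O\big(\log^4(m/n)\big) \]
with high probability in $m$. On four bins, using identities therefore reduces the overload from $m^{\Omega(1)}$ to $O(\log^4 m)$. The main tool is a deterministic strategy for a dynamic vector game, which we analyze by an entropy argument. Our strategy is not computationally efficient.
\end{abstract}

\section{Introduction}

In the 2-choice allocation problem, each ball $x$ hashes to two random bins $h_1(x),h_2(x)\in[n]$ and must be placed in one of them on arrival. At most $m$ balls are present at once. We write $\mu=m/n$, and we call the difference between the maximum load and $\mu$ the \emph{overload}.

Without deletions, the problem is well understood. The \textsc{Greedy} strategy, which picks the emptier bin, has overload $\log_2\log n+O(1)$ with high probability in $n$. This was proved by Azar, Broder, Karlin and Upfal \cite{ABKU} for $m=n$, and by Berenbrink, Czumaj, Steger and V\"ocking \cite{BCSV} for all $m$.

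\paragraph{Reinsertions.}
In a hash table or a storage system, a key may leave and later return with the same hash. This is the \emph{reinsertion/deletion model}. Its difficulty is that the hash of a returning ball has already influenced the state into which the ball is placed. Cole et al.~\cite{CFM} showed in 1998 that \textsc{Greedy} still has maximum load $O(\log\log n)$ when $m=n$. For larger $m$, their witness-tree method bounds the overload by $O(\mu+\log\log n)$; see also \cite{Voc}.

\paragraph{The square-root barrier.}
Two other upper bounds are known in this model. Always using $h_1(x)$ gives overload $O(\sqrt{\mu\log n}+\log n)$. The \textsc{Iceberg} strategy of Bender, Conway, Farach-Colton, Kuszmaul and Tagliavini \cite{Tiny} uses three choices and gives $O(\sqrt{\mu\log\mu}+\log\log n)$. None of these bounds is below $\sqrt\mu$, the typical fluctuation of a bin when balls have no choice at all.

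Bansal and Kuszmaul \cite{BK} got past this barrier in the easier \emph{insertion/deletion model}, where every insertion has a fresh hash. There, their \textsc{ModulatedGreedy} strategy has overload $O(\log m)$. For reinsertions they proved a lower bound. Call a strategy \emph{ID-oblivious} if it sees the hash of an arriving ball but not its identity. On four bins, any such strategy can be driven to overload $m^{\Omega(1)}$ within $\poly(m)$ operations.

\paragraph{Is tight balancing possible with reinsertions?}
The lower bound suggests that it is not. In recent work, Bender, Kuszmaul, Shi and Silver \cite{BKSS} cite it as strong evidence that any fully dynamic strategy with low overload must move balls. Indeed, it is hard to see what identities could offer, since two balls with the same hash have exactly the same options.

\subsection{Results in the Reinsertion/Deletion Model}

We show that identities make an exponential difference. Our strategy is called \CW.

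\begin{theorem}\label{thm:main}
Let $n\ge2$ and $m\ge 2n$. Consider the reinsertion/deletion model with $n$ bins, two choices per ball, and an arbitrarily long oblivious sequence of operations that keeps at most $m$ balls present. At any given moment, with high probability in $m$, the maximum load under \CW{} is at most
\[ m/n+\log_2\log n+O\big(\log^4(m/n)\big). \]
\end{theorem}

By a union bound, the guarantee holds throughout any $\poly(m)$ operations. The lower bound of \cite{BK} therefore fails for general strategies. Smaller values of $m$ are covered by raising $m$ to $2n$.

Neither term of the overload can be dropped. When $m=O(n)$, every online strategy has overload $\log_2\log n-O(1)$, even without deletions \cite{ABKU}. When $n=4$, any guarantee that holds with high probability in $m$ must allow overload $\Omega(\log m)$ \cite{BK}, so the exponent $4$ cannot be lowered below $1$.

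Like the lower bound that it circumvents, Theorem~\ref{thm:main} is information-theoretic. \CW{} is explicit and online, but a direct implementation takes time and space exponential in the number of insertions so far. We leave open both the best exponent and the existence of an efficient implementation.

\subsection{Techniques}

\paragraph{Cancelling noise symbolically.}
Suppose that each ball $x$ adds an independent mean-zero amount $\xi_x$ to some bin, and that on insertion we may adjust this amount by a small correction. We let the correction be a linear form $\sum_y a(y)\xi_y$ over all balls seen so far, and we choose its coefficients \emph{without looking at the values} $\xi_y$. Reinsertions then cause no dependencies at all. What is left is a deterministic game: to each arriving unit vector we must add a short vector, so that the sum over the present balls stays short.

\paragraph{The sand game.}
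We win this game in Section~\ref{sec:game}. As in the stone game of \cite{BK}, a fixed supply of material circulates between the balls and a small pool. Our material is divisible, and each grain of it is labeled by a set of identities. Over the whole supply these sets follow a product distribution, so any sizable part of the supply has small relative entropy, whatever the adversary has done. This lets us hand each ball $x$ a pile of grains that is biased in coordinate $x$ and nearly unbiased elsewhere.

\paragraph{From corrections to placements.}
A real ball cannot make a fractional correction to an arbitrary bin. In Section~\ref{sec:alg} we generate each hash in about $\log_2\mu$ rounds of geometrically decreasing influence. The corrections for one round are paid for by biasing a coin in the next. This balances all but a small fraction of the bins. Section~\ref{sec:bad} shows that the exceptional bins are nearly independent, and Section~\ref{sec:overflow} handles them with \textsc{Greedy}.

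\subsection{Other Related Work}

If balls may be moved, then constant overload is possible. Dietzfelbinger and Weidling \cite{DW} achieve it with $O(\mu)$ expected moves per operation, and \cite{BKSS} reduces this to $O(\log\log\mu)$. Berenbrink, Friedetzky, Kling and Nagel \cite{BFKN} analyze \textsc{Greedy} in the heavily loaded case with fresh hashes and random deletions. Agrawal, Kuszmaul, Wang and Zhao \cite{AKWZ} study reappearing items in a queueing model.

Besides the stone game, several of our ingredients have precedents. Shrinking rounds, each repairing the error of the previous one, appear in the Slice and Spread algorithm of \cite{BKSS}, which moves balls. Capping the bins and passing the excess to a multiple-choice rule is the idea behind \textsc{Iceberg} \cite{Tiny}, which spends additional hash functions on the excess. Section~\ref{sec:overflow} adapts the witness trees of \cite{CFM,Voc}. Our use of the chain rule for relative entropy is familiar from parallel repetition \cite{Raz}.

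\subsection{Preliminaries}

The adversary fixes the sequence of operations in advance, and it may insert a ball only when that ball is absent. The strategy knows $m$ and $n$, sees the identity and hash of each arriving ball, and has private randomness. The hashes $h(x)=(h_1(x),h_2(x))$ are independent and uniform in $[n]^2$. (If the two bins are required to be distinct, as in \cite{BK}, we overwrite $h_2(x)$ by $h_1(x)$ with probability $1/n$, once per ball.) \emph{With high probability in $m$} means with failure probability $O(m^{-c})$ for any desired constant $c$. The constants in Theorem~\ref{thm:main} depend on $c$.

A \emph{stay} $e$ is the period from one insertion of a ball $x_e$ to its next deletion. We write $t_e$ for the time of that insertion, and $S_t$ for the set of stays in progress just after operation $t$. The stays in $S_t$ belong to distinct balls. For numbers $u_e$ and a set $S$, we write $u(S)=\sum_{e\in S}u_e$.

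Let $\kl(a,b)$ be the relative entropy, in nats, of a Bernoulli variable of mean $a$ with respect to one of mean $b$. Its second derivative in $a$ is at least $1/a$, so
\begin{equation}\label{eq:kl}
\kl(a,b)\ge\frac{(a-b)^2}{2\max(a,b)}.
\end{equation}
In particular, $\kl(a,b)\ge a/8$ if $a\ge2b$, and $\kl(a,b)\ge b/8$ if $a\le b/2$.

\section{The Correction Game}\label{sec:game}

This section is entirely deterministic. The \emph{correction game} has parameters $M,\Lambda\ge1$. Each ball $x$ has a \emph{rate} $p_x\in[0,1]$, which is announced at its first insertion. Let $U$ be the set of balls of positive rate. Let $\one_x\in\mathbb R^U$ be the unit vector of $x$, with $\one_x=0$ if $p_x=0$. We measure vectors in the norm suggested by Bernstein's inequality,
\[ \|a\|=\max\Big\{\Lambda\max_x|a(x)|,\ \Big(\Lambda\sum_x p_x\,a(x)^2\Big)^{1/2}\Big\}. \]
An adversary inserts, deletes and reinserts balls. Each stay $e$ arrives with a \emph{coefficient} $z_e\in[-1,1]$ and a \emph{weight} $u_e>0$ satisfying $p_{x_e}|z_e|\le u_e$. The adversary must keep $u(S_t)\le M$. When a stay arrives, the player irrevocably picks a vector $a_e$, supported on the balls seen so far.

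\begin{theorem}\label{thm:game}
Let $\epsilon\in(0,1]$. There are a number $\Gamma=O(\epsilon^{-2}\Lambda\log^2(8M))$ and a strategy for the player such that, for every stay $e$ and every time $t$,
\[ \|a_e\|\le\epsilon u_e\qquad\text{and}\qquad \Big\|\sum_{e\in S_t}(z_e\one_{x_e}+a_e)\Big\|\le\epsilon\big(M-u(S_t)+\Gamma\big). \]
\end{theorem}

It suffices to treat coefficients $z_e\ge0$ and to prove both bounds with $\epsilon/2$ in place of $\epsilon$. We can then play two games, on the positive and negative parts of the coefficients, and subtract the answers.

We describe the strategy as if $U$ were finite and known in advance, and remove this assumption at the end. Set
\[ L=\ln(8M),\qquad q=\frac{\epsilon^2}{5000\Lambda L},\qquad q_x=qp_x,\qquad K=\frac{4000L}{q}. \]
For $X\subseteq U$, write $q(X)=\sum_{x\in X}q_x$.

\subsection{Piles of Sand}

Let $\gamma$ be the distribution of a random set $G\subseteq U$ that contains each $x$ independently with probability $q_x$. A \emph{pile} is a nonnegative measure $\nu$ on the subsets of $U$. We write $|\nu|$ for its total mass and $\nu[y]$ for the mass of the sets containing $y$. A \emph{portion} of a pile is a scalar multiple of it. The \emph{vector} $v(\nu)$ of a pile is given by
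\[ v(\nu)(y)=\frac{4\,(\nu[y]-q_y|\nu|)}{p_y}. \]
The map $v$ is linear, and $v(\gamma)=0$. Thus, however we divide a multiple of $\gamma$ into piles, their vectors sum to zero.

We say that a probability distribution $\rho$ on subsets of $U$ is
\begin{itemize}
\item \emph{diffuse} if $\rho\le e^L\gamma$ pointwise;
\item \emph{plain} if $\rho[y]\le18q_y$ for all $y$;
\item \emph{$x$-marked} if $\rho[x]=q_x+\frac14$, $\rho[y]\le18q_y$ for all $y\ne x$, and $\sum_{y\ne x}\kl(\rho[y],q_y)\le2L$.
\end{itemize}
A ball $y$ is \emph{heavy} for $\rho$ if $\rho[y]>2q_y$. We apply these terms to a pile by normalizing it, and we regard the empty pile as both plain and marked. By convexity, a sum of plain piles is plain and a sum of $x$-marked piles is $x$-marked. Note that an $x$-marked pile $\nu$ of mass $p_xz$ has $v(\nu)(x)=z$.

\begin{lemma}\label{lem:short}
\begin{enumerate}
\item[(a)] The set $Y$ of heavy balls of a diffuse pile satisfies $q(Y)\le4L$.
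\item[(b)] If $\nu$ is plain and diffuse, then $\|v(\nu)\|\le\epsilon|\nu|/2$.
\item[(c)] If $\nu$ is $x$-marked and has mass $p_xz$, then $\|v(\nu)-z\one_x\|\le\epsilon|\nu|/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A diffuse distribution $\rho$ has relative entropy at most $L$ with respect to $\gamma$. As $\gamma$ is a product distribution, $\sum_y\kl(\rho[y],q_y)\le L$. Each heavy $y$ contributes at least $q_y/4$ to this sum, which gives (a).

For (b) and (c), let $\rho=\nu/|\nu|$, and in case (c) ignore coordinate $x$. Each remaining entry of $v(\rho)$ has absolute value at most $72q\le\epsilon/(2\Lambda)$. By \eqref{eq:kl}, $(\rho[y]-q_y)^2\le36q_y\kl(\rho[y],q_y)$. Therefore
\[ \Lambda\sum_y p_y\,v(\rho)(y)^2\le\Lambda\cdot16\cdot36q\cdot2L\le\epsilon^2/4.\qedhere \]
\end{proof}

\subsection{Merging and Splitting}

We need to convert marked sand into plain sand and back. The first direction works as long as no single mark accounts for much of the sand.

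\begin{lemma}[Merging]\label{lem:merge}
For each $x$ in a set $P$, let $\nu_x$ be an $x$-marked pile of mass at most $p_x$. Suppose that $\nu=\sum_{x\in P}\nu_x$ is diffuse and has mass at least $K/2$. Then some subcollection of these piles has a plain sum of mass at least $|\nu|/2$.
\end{lemma}
\begin{proof}
Let $\nu'$ denote the sum of the piles that remain. While some remaining pile $\nu_x$ has $\nu'[x]>18q_x|\nu'|$, discard it. As long as $|\nu'|\ge|\nu|/2$, any such $x$ is heavy for $\nu$. By Lemma~\ref{lem:short}(a), the piles of the heavy balls have total mass at most $4L/q\le|\nu|/2$. So $|\nu'|\ge|\nu|/2$ holds throughout.

At the end, $\nu'[y]\le18q_y|\nu'|$ for every $y$. If $\nu_y$ remains, this is the stopping condition. Otherwise the inequality holds for each remaining pile separately.
\end{proof}

The other direction is the key step. It says that a plain diffuse pile can supply marked sand for all balls outside a small exceptional set.

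\begin{lemma}[Splitting]\label{lem:split}
For every plain diffuse distribution $\rho$ there is a set $B(\rho)\subseteq U$ with $q(B(\rho))\le204L$ and the following property. Let $X\subseteq U\setminus B(\rho)$ satisfy $q(X)\le205L$, and let $0\le\lambda_x\le p_x$ for $x\in X$. Then $K\rho$ can be divided into a plain pile and, for each $x\in X$, an $x$-marked pile of mass $\lambda_x$. Moreover, $B(\gamma)=\emptyset$.
\end{lemma}
\begin{proof}
Let $G\sim\rho$, let $Y$ be the set of heavy balls, and fix a linear order on $U$. For $x\notin Y$, define the random variables
\[ r_x^-=\Pr\big[x\in G\ \big|\ G\cap(Y\cup\{y:y<x\})\big],\qquad r_x^+=\Pr\big[x\in G\ \big|\ G\cap(Y\cup\{y:y>x\})\big], \]
and let $k_x=\E[\kl(r_x^-,q_x)+\kl(r_x^+,q_x)]$. The chain rule for relative entropy, applied once in each direction, gives $\sum_{x\notin Y}k_x\le2L$. Define
\[ B(\rho)=Y\cup\{x\notin Y:k_x>q_x/100\}. \]
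Then $q(B(\rho))\le4L+200L$, and $B(\gamma)=\emptyset$.

\paragraph{The event to condition on.}
Fix $x\in X$, and let $E_x$ be the event that
\[ x\in G,\qquad r_x^-\le2q_x,\qquad r_x^+\le2q_x,\qquad |G\cap X|\le420L. \]
Consider any $y\notin Y$ with $y<x$. Then
\begin{equation}\label{eq:pair}
\Pr[y\in G,\ E_x]\le\E\big[\ind{y\in G}\,\ind{r_x^-\le2q_x}\,r_x^-\big]\le2q_x\,\rho[y]\le4q_xq_y.
\end{equation}
The same bound holds for $y\notin Y$ with $y>x$, using $r_x^+$.

Next we show that $E_x$ accounts for most of the event $x\in G$. By \eqref{eq:kl},
\[ \Pr[x\in G,\ r_x^\pm>2q_x]=\E\big[r_x^\pm\,\ind{r_x^\pm>2q_x}\big]\le8\,\E[\kl(r_x^\pm,q_x)]. \]
Since $\rho$ is diffuse, the exponential Markov inequality under $\gamma$ gives
\[ \Pr[x\in G,\ |G\cap X|>420L]\le e^L\cdot q_x\cdot e^{2q(X)+1-420L}\le q_xe^{1-9L}\le q_x/100. \]
Hence $\Pr[x\in G,\ \neg E_x]\le8k_x+q_x/100\le0.09q_x$.

Let $T=G\cap Y$, and call a value of $T$ \emph{rich} if $\Pr[E_x\mid T]\ge q_x/4$. By convexity, $\E[\kl(\Pr[x\in G\mid T],q_x)]\le k_x$. So by \eqref{eq:kl}, we have $\Pr[x\in G\mid T]<q_x/2$ with probability at most $0.08$. By Markov's inequality, we have $\Pr[x\in G,\ \neg E_x\mid T]>q_x/4$ with probability at most $0.36$. Thus $T$ is rich with probability at least $1/2$.

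\paragraph{The marked piles.}
Define a distribution $\sigma_x$ as follows. Draw $T$ as under $\rho$. If $T$ is rich, draw $G$ from $\rho$ conditioned on $T$ and $E_x$. Otherwise, draw $G$ from $\rho$ conditioned on $T$ alone. Then $\sigma_x[x]\ge1/2$, whereas $\rho[x]\le2q_x$. So some mixture $\tau_x$ of $\sigma_x$ and $\rho$ has $\tau_x[x]=q_x+\frac14$. By construction,
\begin{equation}\label{eq:tau}
\tau_x[y]=\rho[y]\ \text{ for all }y\in Y,\qquad\text{and}\qquad \tau_x\le\Big(1+\frac4{q_x}\ind{E_x}\Big)\rho .
\end{equation}
For $y\in Y$ we get $\tau_x[y]\le18q_y$ because $\rho$ is plain. For all other $y\ne x$, \eqref{eq:pair} and \eqref{eq:tau} give $\tau_x[y]\le2q_y+16q_y$.

Let $\gamma'$ be the marginal of $\gamma$ on $U\setminus\{x\}$. Since $E_x$ implies $x\in G$, \eqref{eq:tau} shows that the corresponding marginal of $\tau_x$ is at most $e^L\gamma'+(4/q_x)e^Lq_x\gamma'=5e^L\gamma'$. Therefore $\sum_{y\ne x}\kl(\tau_x[y],q_y)\le L+\ln5\le2L$, and $\tau_x$ is $x$-marked.

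\paragraph{The remainder.}
At most $420L$ of the events $E_x$ hold at once. So by \eqref{eq:tau},
\[ \sum_{x\in X}\lambda_x\tau_x\le\frac{q(X)+4\cdot420L}{q}\,\rho\le\frac K2\,\rho . \]
Thus $\nu=K\rho-\sum_x\lambda_x\tau_x$ is a pile of mass at least $K/2$. For $y\in Y$ we have $\nu[y]=\rho[y]\,|\nu|$, and for $y\notin Y$ we have $\nu[y]\le2q_yK\le4q_y|\nu|$. Hence $\nu$ is plain.
\end{proof}

\subsection{The Sand Game}

The remaining obstacle is that the adversary may insert an exceptional ball. We deal with this by preparing marked sand for each ball just \emph{before} it becomes exceptional.

The player keeps the measure $(M+3K)\gamma$ divided into the following piles.
\begin{itemize}
\item Each current stay $e$ holds an $x_e$-marked pile of mass $p_{x_e}z_e$ and a plain diffuse pile of mass $u_e-p_{x_e}z_e$.
\item The \emph{reserve} is a plain pile $K\rho$ of mass $K$.
\item The \emph{shelf} holds an $x$-marked pile $\nu_x$, possibly empty, for each $x\in U$.
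\item The \emph{store} is a plain pile that contains everything else.
\end{itemize}
Any sum of these piles that has mass at least $K/2$ is diffuse, because $2(M+3K)/K\le8M=e^L$.

The \emph{stock} of $x$ is $|\nu_x|$ plus the mass of the marked pile held by the current stay of $x$, if there is one. We maintain two invariants between operations.
\begin{enumerate}
\item[(I1)] The stock of each $x$ is at most $p_x$, with equality if $x\in B(\rho)$.
\item[(I2)] The shelf has total mass at most $K$. Consequently, the store has mass at least $K+M-u(S_t)$.
\end{enumerate}
Initially the reserve and the store are multiples of $\gamma$, and the shelf is empty.

To \emph{tidy} the shelf, repeat the following while the piles $\nu_x$ with $x\notin B(\rho)$ have total mass at least $K/2$: apply Lemma~\ref{lem:merge} to them, and move the resulting plain pile to the store. Tidying preserves (I1). It also establishes (I2), since the piles with $x\in B(\rho)$ have total mass at most $204L/q\le K/2$.

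When a stay ends, its marked pile goes to the shelf, its plain pile goes to the store, and we tidy. When a stay $e$ of a ball $x$ begins, we take four steps. (If $p_x=0$, omit the parts that involve $x$.)
\begin{enumerate}
\item Set aside a portion $K\rho'$ of the store, of mass $K$.
\item Apply Lemma~\ref{lem:split} to the reserve $K\rho$ with $X=(B(\rho')\cup\{x\})\setminus B(\rho)$. Put the marked piles on the shelf, choosing their masses so that each $y\in X$ has stock exactly $p_y$. Move the plain remainder to the store, and make $K\rho'$ the new reserve.
\item Give $e$ a portion of $\nu_x$ of mass $p_xz_e$, and tidy.
\item Give $e$ a portion of the store of mass $u_e-p_xz_e$.
\end{enumerate}
The player answers with $a_e=v(\nu^e)-z_e\one_x$, where $\nu^e$ is the sum of the two piles given to $e$.

\begin{proof}[Proof of Theorem~\ref{thm:game}]
We first check that the steps can be carried out. Step 1 is possible by (I2). Both $\rho$ and $\rho'$ are plain and diffuse, and $q(X)\le204L+1\le205L$, so Step 2 is possible. After Step 2, (I1) holds for the new reserve, and the stock of $x$ is $p_x$. Since $x$ was absent, all of this stock is on the shelf, so Step 3 is possible. After tidying, the store has mass at least $K+u_e-p_xz_e$. So Step 4 is possible, and the portion it hands out is diffuse.

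Lemma~\ref{lem:short} gives $\|a_e\|\le\epsilon u_e/2$. Since the vectors of all piles sum to zero, $\sum_{e\in S_t}(z_e\one_{x_e}+a_e)$ is the negative of the combined vector of the reserve, the store and the shelf. These have total mass $M+3K-u(S_t)$. By Lemma~\ref{lem:short}, their combined vector has norm at most
\[ \frac\epsilon2\big(M+3K-u(S_t)\big)+\Big\|\sum_x\frac{|\nu_x|}{p_x}\one_x\Big\|. \]
By (I1) and (I2), the last term is at most $\max\{\Lambda,\sqrt{\Lambda K}\}\le\epsilon K/2$. This proves both bounds, with $\Gamma=4K$.

Finally, order the balls by first appearance. By induction, in every pile, a ball $y$ that has not yet appeared belongs to $G$ with probability $q_y$, independently of all other balls. Such a ball is not heavy, has $k_y=0$, has a zero entry in every vector, and affects none of the choices above. So the player can leave $y$ out until it arrives, and needs no advance knowledge of $U$ or of the rates.
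\end{proof}

\section{\CW: Turning Corrections into Placements}\label{sec:alg}

We now return to balls and bins, with $\mu=m/n\ge2$. Let $A$ be a large absolute constant, which is fixed in Section~\ref{sec:bad}. Let $C\ge4$ be a large constant that depends on the desired failure probability. Set
\[ \theta=10^{-3},\qquad \epsilon=\frac{\theta}{A+2},\qquad \Lambda=C\ln\mu,\qquad R=\lceil\log_2\mu\rceil\le\Lambda. \]
Fix $\Gamma=O(\log^3\mu)$ large enough that $\Gamma\ge\Lambda/\epsilon^2$ and that Theorem~\ref{thm:game} holds with this $\Gamma$ for every $M\in[1,10(\mu+\Gamma)]$. This is possible because the bound in that theorem is polylogarithmic in $M$. Let $\Delta=50R\Gamma=O(\log^4\mu)$.

\subsection{A Basic Gadget}

A \emph{gadget} of \emph{capacity} $M\in[1,10(\mu+\Gamma)]$ turns the vectors of Theorem~\ref{thm:game} into numbers. It receives the inputs $p_x,z_e,u_e$ of a correction game. It also receives a \emph{coin} $\beta_x\in\{0,1\}$ for each ball, with $\beta_x=0$ if $p_x=0$. We call $z_e(\beta_{x_e}-p_{x_e})$ the \emph{noise} of the stay $e$.

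We allow the total weight to exceed $M$. A stay $e$ with $u(S_{t_e})>M$ is \emph{skipped} and gets $a_e=0$. Let $O_t\subseteq S_t$ be the skipped stays in progress. The other stays always have total weight at most $M$, and they get their vectors $a_e$ from Theorem~\ref{thm:game}. The gadget outputs the \emph{correction} $c_e$, defined as the point of $[-\theta u_e,\theta u_e]$ closest to $\langle a_e,\beta-p\rangle$.

For the analysis, define
\[ X_e=\frac{\langle a_e,\beta-p\rangle}{\epsilon u_e},\qquad X(t)=\frac{\big\langle\sum_{e\in S_t}(z_e\one_{x_e}+a_e),\ \beta-p\big\rangle}{\epsilon\,\big(M-u(S_t)+2u(O_t)+2\Gamma\big)}. \]
The \emph{score} of the gadget at time $t$ is
\[ \frac12\cosh(\Lambda X(t))+\frac1{2M}\sum_{e\in S_t\setminus O_t}u_e\cosh(\Lambda X_e). \]
The gadget is \emph{quiet} at time $t$ if its score is at most $e^{A\Lambda}$.

\begin{lemma}[Correction gadget]\label{lem:gadget}
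\begin{enumerate}
\item[(a)] If the gadget is quiet at time $t$, then
\[ \Big|\sum_{e\in S_t}\big(z_e(\beta_{x_e}-p_{x_e})+c_e\big)\Big|\le\theta\big(M-u(S_t)+2u(O_t)\big)+\Gamma. \]
\item[(b)] The score is a combination, with nonnegative multipliers of sum at most $1$, of terms $\exp\langle f,\beta-p\rangle$ in which $\max_x|f(x)|\le1$ and $\sum_xp_xf(x)^2\le\Lambda$. The multipliers and the vectors $f$ are determined by the inputs other than the coins.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Quietness gives $|X(t)|\le A+2$. So if each $c_e$ were equal to $\langle a_e,\beta-p\rangle$, the bound would hold with $2\theta\Gamma$ in place of $\Gamma$. Restricting the corrections to their intervals changes the sum by at most
\[ \sum_{e\in S_t\setminus O_t}\epsilon u_e\max\{0,|X_e|-A-2\}\le\sum_{e\in S_t\setminus O_t}u_e\,e^{\Lambda(|X_e|-A-2)}\le4Me^{-2\Lambda}\le\frac{40(\mu+\Gamma)}{\mu^8}\le\frac\Gamma2. \]

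(b) It suffices to show that $X(t)$ and each $X_e$ have the form $\langle a,\beta-p\rangle$ with $\|a\|\le1$. For $X_e$, this is Theorem~\ref{thm:game}. For $X(t)$, the stays that were not skipped contribute a vector of norm at most $\epsilon(M-u(S_t)+u(O_t)+\Gamma)$ to the numerator. The skipped stays belong to distinct balls, so they contribute a vector of norm at most $\max\{\Lambda,\sqrt{\Lambda u(O_t)}\}\le\epsilon(\Gamma+u(O_t))$.
\end{proof}

\subsection{The Algorithm}

\paragraph{Scripts.}
Let $w_s=2^{-s}$ and $W_s=w_1+\dots+w_s$, with $W_0=0$. Each ball has an independent random \emph{script}, which selects one of $R$ proposed hashes by weighted reservoir sampling. Start with a uniform pair $H_0\in[n]^2$, and let $\pi_1$ be the uniform distribution on $[n]$. In round $s=1,\dots,R$:
\begin{itemize}
\item Draw $i_s$ from $\pi_s$, and draw $j_s$ uniformly from $[n]$.
\item Draw a bit $\alpha_s$ with mean $w_s/W_s$. Set $H_s=(i_s,j_s)$ if $\alpha_s=1$, and $H_s=H_{s-1}$ otherwise.
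\item Let $Q_s=(Q_{s,1},\dots,Q_{s,4})$ list $i_s$, $j_s$ and the two entries of $H_{s-1}$, and set
\[ \pi_{s+1}(b)=\frac12\pi_s(b)+\frac1{16}\sum_{k=1}^4\Big(\frac1n+\ind{Q_{s,k}=b}\Big). \]
\end{itemize}
A script mentions at most $J=2R+2$ bins. Let $\omega_x(b)=1/n+\ind{\text{the script of $x$ mentions $b$}}$. By induction on $s$,
\begin{equation}\label{eq:pi}
\frac1{2n}\le\pi_s(b)\le\omega_x(b),\qquad\text{and}\qquad\pi_{s+1}(b)\ge\frac1{16}\ \text{ if }b\in Q_s.
\end{equation}

\begin{lemma}\label{lem:script}
The pair $H_R$ is uniform in $[n]^2$, and each $Q_{s,k}$ is uniform in $[n]$. The probability that $r$ specified entries $Q_{s,k}$ take $r$ specified distinct values is at most $n^{-r}$.
\end{lemma}
\begin{proof}
Each $\pi_s$ is a mixture, with fixed proportions, of the uniform distribution and point masses on earlier entries of the script. Condition on the component used for each $i_s$, and on all the bits $\alpha_s$. Every entry is now a copy of a fixed member of a family of independent uniform bins. This gives the claims about the entries $Q_{s,k}$. Since $\alpha_1=1$, we have $H_R=(i_s,j_s)$ for a fixed $s$, and these two bins are copies of different members.
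\end{proof}

When a ball $x$ first arrives, \CW{} samples its script conditioned on $H_R=h(x)$, and keeps that script forever. By Lemma~\ref{lem:script}, the scripts are independent and have exactly the distribution described above.

\paragraph{Weights.}
In round $s$, a ball can influence bin $b$ in proportion to $\pi_s(b)$. We need weights that are close to $\pi_s(b)$ but whose sum over the present balls hardly fluctuates. For each bin $b$, round $s$ and $k\in[4]$, we run a \emph{weight gadget} with
\[ M=\mu,\qquad \beta_x=\ind{Q_{s,k}=b},\qquad p_x=u_e=1/n,\qquad z_e=1. \]
These gadgets never skip a stay. Writing $\hat c_e^{\,s,k}(b)$ for their corrections, we define
\begin{equation}\label{eq:u}
u_e^1(b)=\frac1n,\qquad u_e^{s+1}(b)=\frac12u_e^s(b)+\frac1{16}\sum_{k=1}^4\Big(\frac1n+\ind{Q_{s,k}=b}+\hat c_e^{\,s,k}(b)\Big).
\end{equation}
Here and below, script variables refer to the ball $x_e$. Since $|\hat c_e^{\,s,k}(b)|\le\theta/n$, we always have
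\begin{equation}\label{eq:upi}
(1-\theta)\pi_s(b)\le u_e^s(b)\le(1+\theta)\pi_s(b)\qquad\text{and}\qquad u_e^s(b)\le2u_e^{s+1}(b).
\end{equation}

\paragraph{Choosing a bin.}
Algorithm~\ref{alg:cw} gives the insertion procedure. In round $s$, the stay chooses between $i_s$ and $j_s$ using a fresh bit $\chi_s$. The bias of this bit pays for the corrections $c_e^{s-1}$ of the previous round. A deletion is simply reported to all the gadgets.

\begin{algorithm}[ht]
\caption{The \CW{} strategy, for a new stay $e$.}\label{alg:cw}
\begin{algorithmic}
\State Pass $e$ to all weight gadgets, and compute the weights \eqref{eq:u}.
\State Let $D_0$ be the first entry of $H_0$, and let $c_e^0(b)=0$ for all $b$.
\For{$s=1,\dots,R$}
\State For each bin $b$, define $\phi_s(b)$ by the equation $w_s\pi_s(b)\phi_s(b)=\frac12w_su_e^s(b)+c_e^{s-1}(b)$.
\State Draw a bit $\chi_s$ with mean $\phi_s(i_s)$. Let $d_s=i_s$ if $\chi_s=1$, and $d_s=j_s$ otherwise.
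\State Let $D_s=d_s$ if $\alpha_s=1$, and $D_s=D_{s-1}$ otherwise.
\State For each bin $b$, pass $e$ to the four noise gadgets of $(b,s)$. Let $c_e^s(b)$ be the sum of their corrections.
\EndFor
\State Call $D_R$ the \emph{target} of $e$.
\If{at most $\mu+\Delta$ current stays, including $e$, have this target}
\State Place the ball in bin $D_R$, as a \emph{regular} ball.
\Else
\State Place it, as an \emph{overflow} ball, in whichever of its two bins has fewer overflow balls (ties go to $h_1$).
\EndIf
\end{algorithmic}
\end{algorithm}

Each round has four sources of randomness: $i_s$, $j_s$, $\chi_s$ and $\alpha_s$. Accordingly, each pair $(b,s)$ has four \emph{noise gadgets}. They have capacity $20w_s(\mu+\Gamma)$ and the following inputs.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l|l|l}
 &\text{coin}&\text{rate}&\text{coefficient}&\text{weight}\\\hline
1&\ind{i_s=b}&\pi_s(b)&w_s\phi_s(b)&20w_su_e^s(b)\\
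2&\ind{j_s=b}&1/n&w_s(1-\phi_s(i_s))&20w_su_e^s(b)\\
3&\chi_s\ind{b\in Q_s}&\phi_s(i_s)\ind{b\in Q_s}&w_s(\ind{i_s=b}-\ind{j_s=b})&20w_su_e^{s+1}(b)\\
4&\alpha_s\ind{b\in Q_s}&(w_s/W_s)\ind{b\in Q_s}&W_s(\ind{d_s=b}-\ind{D_{s-1}=b})&20w_su_e^{s+1}(b)
\end{array}
\]
In rows 1, 2 and 4, the coin and the rate depend only on the script, so they are the same for all stays of a ball. The gadget in row 3 treats every stay as a new ball.

\paragraph{The algorithm is well defined.}
By \eqref{eq:upi},
\begin{equation}\label{eq:c}
|c_e^s(b)|\le\theta\cdot20w_s\big(2u_e^s(b)+2u_e^{s+1}(b)\big)\le0.24\,w_{s+1}u_e^{s+1}(b).
\end{equation}
It follows inductively that $\phi_s(b)\in[1/4,3/4]$. Also by induction, $D_s$ is an entry of $H_s$. So the target is one of the two bins of the ball, and the coefficients in rows 3 and 4 vanish unless $b\in Q_s$. The requirement $p_{x_e}|z_e|\le u_e$ now follows in each row from \eqref{eq:pi} and \eqref{eq:upi}. Finally, the capacities lie in $[1,10(\mu+\Gamma)]$ because $w_R\mu\ge1/2$.

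\subsection{Analysis}

Let $\ell_b(t)$ be the number of stays in $S_t$ with target $b$. Let $Z_b(t)$ be the sum of the scores at time $t$ of the $4R$ weight gadgets of $b$. Define
\begin{align*}
\Phi(b,t)&=\text{the sum of the scores at time $t$ of the $4R$ noise gadgets of $b$},\\
\Psi(b,t)&=Z_b(t)+\sum_{e\in S_t}\omega_{x_e}(b)\,Z_b(t_e).
\end{align*}
Bin $b$ is \emph{good} at time $t$ if both quantities are at most $e^{A\Lambda}$, and \emph{bad} otherwise. A time is \emph{crowded} if more than $n/\mu$ bins are bad at that time.

\begin{lemma}\label{lem:good}
If time $t$ is not crowded and bin $b$ is good at time $t$, then $\ell_b(t)\le\mu+\Delta$.
\end{lemma}
\begin{proof}
Let $\bar\ell=|S_t|/n$ and $g=\mu-\bar\ell\ge0$. All weight gadgets of $b$ are quiet at time $t$. So Lemma~\ref{lem:gadget}(a) and induction on \eqref{eq:u} give, for all $s\le R+1$,
\begin{equation}\label{eq:usum}
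\Big|\sum_{e\in S_t}u_e^s(b)-\bar\ell\Big|\le\theta g+\Gamma.
\end{equation}
In particular, the sum is at most $\mu+\Gamma$. The same conclusion holds at any time at which these gadgets are all quiet.

Hence a noise gadget of $b$ can skip a stay $e$ only if $Z_b(t_e)>e^{A\Lambda}$. Since $\Psi(b,t)\le e^{A\Lambda}$, the skipped stays in $S_t$ satisfy $\sum_e\omega_{x_e}(b)\le1$. By \eqref{eq:pi} and \eqref{eq:upi}, each noise gadget of $b$ therefore has $u(O_t)\le11$. By \eqref{eq:usum}, a noise gadget of round $s$ also has $M-u(S_t)\le21w_sg+20\Gamma$. Let $N_e^s(b)$ be the total noise of $e$ in the four noise gadgets of $(b,s)$. These gadgets are quiet, so Lemma~\ref{lem:gadget}(a) gives
\begin{equation}\label{eq:cancel}
\Big|\sum_{e\in S_t}\big(N_e^s(b)+c_e^s(b)\big)\Big|\le84\theta w_sg+8\Gamma.
\end{equation}

We now express the load in terms of the noise. For each stay, we have the identities
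\begin{align*}
W_s\ind{D_s=b}-W_{s-1}\ind{D_{s-1}=b}&=w_s\ind{d_s=b}+W_s\big(\ind{d_s=b}-\ind{D_{s-1}=b}\big)\Big(\alpha_s-\frac{w_s}{W_s}\Big),\\
\ind{d_s=b}&=\phi_s(b)\ind{i_s=b}+(1-\phi_s(i_s))\ind{j_s=b}\\
&\qquad+\big(\ind{i_s=b}-\ind{j_s=b}\big)\big(\chi_s-\phi_s(i_s)\big).
\end{align*}
Comparing them with the table, we obtain
\[ W_s\ind{D_s=b}-W_{s-1}\ind{D_{s-1}=b}=w_s\pi_s(b)\phi_s(b)+\frac{w_s(1-\phi_s(i_s))}{n}+N_e^s(b). \]
The middle term on the right does not depend on $b$. Substitute the definition of $\phi_s(b)$, and sum over all rounds and all $e\in S_t$. For some number $\kappa$ that does not depend on $b$, this gives
\[ W_R\,\ell_b(t)=\kappa+\sum_{s=1}^R\frac{w_s}2\sum_{e\in S_t}u_e^s(b)+\sum_{s=1}^R\sum_{e\in S_t}\big(N_e^s(b)+c_e^s(b)\big)-\sum_{e\in S_t}c_e^R(b). \]
The last sum consists of the corrections that are never paid. By \eqref{eq:c}, its absolute value is at most $0.24w_{R+1}(\mu+\Gamma)\le\Gamma$. Using \eqref{eq:usum}, \eqref{eq:cancel} and $W_R\ge1/2$, we conclude that
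\[ \big|\ell_b(t)-\kappa/W_R-\bar\ell/2\big|\le85\theta g+20R\Gamma. \]
This holds for every good bin, so the values $\ell_b(t)$ of any two good bins differ by at most $g+40R\Gamma$. There are at least $n(1-1/\mu)$ good bins, so one of them has value at most $\bar\ell/(1-1/\mu)\le\bar\ell+2$. Hence every good bin has $\ell_b(t)\le\bar\ell+2+g+40R\Gamma\le\mu+\Delta$.
\end{proof}

\section{Bad Bins Are Rare and Nearly Independent}\label{sec:bad}

Overflow balls reuse the hashes that determined their targets. We therefore need a bound on bad bins that survives conditioning on some of the hashes. For a set $F$ of balls, let $\Pr_F$ and $\E_F$ denote conditioning on arbitrary fixed scripts for the balls in $F$. In this section, hidden constants are absolute. In particular, they do not depend on $A$ or $C$.

\begin{lemma}\label{lem:bad}
There are absolute constants $A$ and $A_1$ such that, for all distinct bins $b_1,\dots,b_r$, all times $t_1,\dots,t_r$ and all sets $F$,
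\[ \Pr\nolimits_F[\,b_k\text{ is bad at time }t_k\text{ for every }k\,]\le e^{-\Lambda r}\mu^{A_1|F|}. \]
\end{lemma}

We begin with a bound on products of scores.

\begin{claim}\label{clm:moment}
Let $b_1,\dots,b_r$ be distinct bins, and let $Z_k$ be the score of a fixed gadget of $b_k$ at a fixed time. If these gadgets are all noise gadgets or all weight gadgets, then $\E_F[\prod_kZ_k]\le\exp(O(\Lambda r+R|F|))$.
\end{claim}
\begin{proof}
\emph{Noise gadgets.} Reveal all the pairs $H_0$, and then reveal the remaining randomness in $4R$ stages. For each $s$ in turn, reveal $i_s$ for all balls, then $j_s$ for all balls, then $\chi_s$ for all stays, and then $\alpha_s$ for all balls. Each noise gadget belongs to one stage. By inspection of the table, its rates, coefficients and weights are determined by the earlier stages, for the whole sequence of operations. Given the earlier stages, the coins of different balls outside $F$ are independent, and their means are the stated rates. (In row 3, this holds for all stays.)

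Consider the $r'$ chosen gadgets that belong to one stage, and condition on the earlier stages. By Lemma~\ref{lem:gadget}(b), to bound the expected product of their scores it suffices to bound $\E_F[\prod_xe^{V_x}]$, where
\begin{equation}\label{eq:V}
V_x=\sum_kf_k(x)(\beta_{k,x}-p_{k,x}),\qquad|f_k(x)|\le1,\qquad\sum_xp_{k,x}f_k(x)^2\le\Lambda,
\end{equation}
and the vectors $f_k$ are fixed. Since the bins are distinct, $\sum_k\beta_{k,x}\le4$ and $\sum_kp_{k,x}\le4$. So $|V_x|\le8$ for every $x$. For $x\notin F$, the variable $V_x$ has mean zero, and by Cauchy--Schwarz its variance is at most $4\sum_kp_{k,x}f_k(x)^2$. Thus
\begin{equation}\label{eq:mgf}
\E_F[e^{V_x}]\le\exp\Big(O\Big(\sum_kp_{k,x}f_k(x)^2\Big)\Big)\qquad\text{for }x\notin F.
\end{equation}
The conditional expectation for this stage is therefore at most $\exp(O(\Lambda r'+|F|))$. A score is determined once its stage has been revealed, so we may multiply these bounds over the $4R$ stages.

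\emph{Weight gadgets.} Here all inputs other than the coins are deterministic. It again suffices to consider \eqref{eq:V}, now with $p_{k,x}=1/n$, and the variables $V_x$ are independent. For $x\in F$ we have $V_x\le J+1=O(R)$. For $x\notin F$, write $f_k=f_k(x)$ and $\sigma=\frac1n\sum_k|e^{f_k}-1|$. Since $r\le n$, we have $\sigma\le2$ and $\sigma^2\le\frac4n\sum_kf_k^2$. Expanding the product below and applying Lemma~\ref{lem:script} gives
\[ \E\prod_k\big(1+(e^{f_k}-1)\beta_{k,x}\big)\le1+\frac1n\sum_k(e^{f_k}-1)+\sum_{j\ge2}\frac{\sigma^j}{j!}\le\exp\Big(\frac1n\sum_kf_k+O\Big(\frac1n\sum_kf_k^2\Big)\Big). \]
So \eqref{eq:mgf} holds again, and the claim follows by multiplying over all balls.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
We first show that, for any number $r$ of distinct bins,
\begin{equation}\label{eq:both}
\E_F\prod_k\Phi(b_k,t_k)\le e^{O(\Lambda r+R|F|)}\qquad\text{and}\qquad\E_F\prod_k\Psi(b_k,t_k)\le e^{O(\Lambda r+R|F|)}.
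\end{equation}
The first product expands into $(4R)^r$ products of scores, so its bound follows from Claim~\ref{clm:moment}.

Each term in the expansion of the second product consists of $r$ scores and at most $r$ factors $\omega_x(b_k)$. Condition also on the scripts of the balls that appear in those factors, and apply Claim~\ref{clm:moment} with the enlarged set $F$. Summing over the terms gives
\[ \E_F\prod_k\Psi(b_k,t_k)\le(4R)^r\,e^{O(\Lambda r+R(|F|+r))}\;\E_F\prod_k(1+\mu+n_k), \]
where $n_k$ counts the balls present at time $t_k$ whose scripts mention $b_k$. We have $1+\mu+n_k\le J\mu\,e^{n_k/(J\mu)}$. The balls contribute independently to $\sum_kn_k$, each contributes at most $J$, and those outside $F$ contribute at most $rJ\mu$ in expectation. Since $e^y\le1+2y$ on $[0,1]$, the last expectation is at most $(J\mu)^re^{2r+|F|}$. As $R$ and $\ln\mu$ are at most $\Lambda$, this proves \eqref{eq:both}.

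If all $r$ bins are bad, then for some $r'=\lceil r/2\rceil$ of them the same one of $\Phi$ and $\Psi$ exceeds $e^{A\Lambda}$. By \eqref{eq:both}, Markov's inequality and a union bound, this has probability at most
\[ 2^{r+1}\,e^{-A\Lambda r'}\,e^{O(\Lambda r'+R|F|)}. \]
Since $R=O(\log\mu)$, the lemma follows by taking $A$ and $A_1$ large enough.
\end{proof}

\section{Handling the Overflow Balls}\label{sec:overflow}

No bin ever contains more than $\mu+\Delta$ regular balls, because the youngest of them counted all the others when it was placed. So Theorem~\ref{thm:main} follows from the next proposition.

\begin{proposition}
At any given time $t^*$, with high probability in $m$, every bin contains at most $\log_2\log n+O(1)$ overflow balls.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:good}, if a stay $e$ overflows and $t_e$ is not crowded, then one of the two bins of $x_e$ is bad at time $t_e$. Let $A_2=A_1+7$ and $\eta=1/(10A_2)$.

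Suppose first that $\mu\ge n^\eta$, so that $m\le\mu^{1+1/\eta}$. By Lemma~\ref{lem:bad}, the probability that some bin is bad at some time $t_e$ with $e\in S_{t^*}$ is at most $mn\mu^{-C}$. For large $C$, it follows that with high probability there are no overflow balls at time $t^*$.

From now on, suppose that $\mu<n^\eta$, so that $m\le n^2$. Fix a large integer constant $c$, and let $r=\lceil c\log_2n\rceil$ and $k^*=\lceil\log_2r\rceil+2c$. We show that the probability that some bin $b^*$ has at least $k^*$ overflow balls at time $t^*$ is $O(n^{1-c/2})$.

\paragraph{Building a witness.}
We define a procedure $\textsc{Visit}(b,t,k)$, which requires that bin $b$ has at least $k$ overflow balls at time $t$. Let $e_1,\dots,e_k$ be the stays of the $k$ oldest, in order of insertion. For $j=1,\dots,k$, let $b'$ be the other bin of $x_{e_j}$, which may equal $b$. Overflow balls are placed greedily, so $b'$ had at least $j-1$ overflow balls at time $t_{e_j}-1$. If $b'$ has already been visited, record a \emph{collision}. Otherwise, record $e_j$ as a \emph{tree edge} from $b$ to $b'$, and call $\textsc{Visit}(b',t_{e_j}-1,j-1)$ before going on to the next $j$.

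Run $\textsc{Visit}(b^*,t^*,k^*)$, and halt as soon as there are $r$ tree edges or $c$ distinct balls have caused collisions.

The ball through which a bin is reached is absent at the time used for the visit to that bin, and the balls examined in one visit are distinct. So, despite reinsertions, the tree edges belong to distinct balls, and none of these balls causes a collision. Any other ball causes at most two collisions, one at each of its bins. Hence there are fewer than $2c$ collisions.

The halting condition must be reached. Otherwise, one of the last $2c$ stays examined at the root would be a tree edge with no collision below it. A collision-free call with parameter $k$ visits $2^k$ bins, so there would be at least $2^{k^*-2c}\ge r$ tree edges.

\paragraph{The witness contains many bad bins.}
Every stay that is examined lies in a set of at most $(m+1)^{k^*}$ stays that depends only on the sequence of operations. By Lemma~\ref{lem:bad} with $r_0=\lceil n/\mu\rceil$ bins, a fixed time is crowded with probability at most
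\[ \binom n{r_0}e^{-\Lambda r_0}\le(e\mu^{1-C})^{r_0}\le e^{-n/\mu}. \]
So, except with probability $n^{-\omega(1)}$, none of these stays begins at a crowded time. In that case, every tree edge $e$ has an endpoint that is bad at time $t_e$.

Suppose that the tree has $v$ edges and $I$ internal vertices. Each leaf was visited with parameter $0$, or was the site of a collision, or was the last vertex reached. Each internal vertex has at most one child of the first kind, so $v+1\le2I+2c$. Choose one child edge at each internal vertex. A bin is an endpoint of at most two chosen edges. We thus find at least $I/2\ge v/4-c$ distinct bins, each of which is bad at the insertion time of its own chosen edge.

\paragraph{Counting witnesses.}
A witness consists of the tree, these bad bins, and $c'$ collision balls. If we halted with $v=r$, we take $c'=0$. Otherwise we take $c'=c$. For given $v$ and $c'$, there are at most
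\begin{itemize}
\item $4^v$ shapes for the tree, and $n^{v+1}$ choices for its bins;
\item $m^v$ choices for its stays, since each is in progress at a time determined by the edge above it (or at time $t^*$);
\item $((v+1)^2m)^{c'}$ choices for the collision balls and their endpoints;
\item $3^v$ ways for the edges to designate the bad bins.
\end{itemize}
The $v+c'$ balls are distinct, so they have the specified hashes with probability at most $(2/n^2)^{v+c'}$. This event depends only on their scripts, so we may apply Lemma~\ref{lem:bad} with these balls as $F$. The probability that some such witness occurs is then at most
\[ n\,(24\mu)^v\Big(\frac{2\mu(v+1)^2}n\Big)^{c'}\mu^{A_1(v+c')}\,\mu^{-C\max\{0,\,v/4-c\}}. \]
Take $C\ge4A_2$, so that the last factor is at most $\mu^{-A_2(v-4c)}$. Since $24\mu\le\mu^6$ and $\mu^{5cA_2}\le n^{c/2}$, the whole expression is at most
\[ n^{1+c/2}\,2^{-v}\Big(\frac{(v+1)^2}n\Big)^{c'}. \]
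For $v=r$ and $c'=0$, this is at most $n^{1-c/2}$. For $c'=c$, its sum over all $v$ is $O(n^{1-c/2})$. Since $m\le n^2$ and $c$ is arbitrary, this proves the proposition, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
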